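\documentclass[11pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cf}{{\rm cf}}
\newcommand{\rest}{\upharpoonright}
\DeclareMathOperator{\dom}{dom}
\newcommand{\pf}{\par\noindent\emph{Proof}. \newline}
\newcommand{\qedref}[1]{\par\hfill$\square_{\ref{#1}}$\par\medskip}

\title{Dowker filters in ZFC}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove in ZFC that there is a Dowker filter over $\omega_2$.
This solves a problem of Dowker from 1952, at the least possible cardinal.
We deduce that a cardinal carries a uniform Dowker filter iff it is at least $\aleph_2$.
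If $\kappa$ is regular and uncountable, or $\kappa=\aleph_\omega$, then $\kappa^+$ carries a Dowker filter for which all sets of size less than $\kappa$ are small.
\end{abstract}

\maketitle

\section{Introduction}

Suppose that $\mathscr{F}$ is a filter over a cardinal $\lambda$, and that a set $f(\alpha)\in\mathscr{F}$ has been chosen for each $\alpha\in\lambda$.
Two ordinals $\alpha<\beta$ form a \emph{mutual pair} of $f$ iff $\alpha\in f(\beta)$ and $\beta\in f(\alpha)$.
By shrinking the values of $f$ one can try to get rid of mutual pairs.
An ambitious goal is to remove all of them.
A modest goal is to remove those which cross a prescribed partition of $\lambda$ into two parts.
In 1952 Dowker, \cite{Do}, asked whether there is a filter for which the modest goal is always attainable and the ambitious one is not.

\begin{definition}
\label{defdowker} Dowker filters. \newline
A filter $\mathscr{F}$ over $\lambda$ is a \emph{Dowker filter} iff:
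\begin{enumerate}
\item [$(\aleph)$] $\mathscr{F}$ is \emph{anti-free}: every $f:\lambda\rightarrow\mathscr{F}$ has a mutual pair.
\item [$(\beth)$] Every $e\in{}^\lambda 2$ is \emph{coded} by some $f_e:\lambda\rightarrow\mathscr{F}$, which means that $e(\alpha)=e(\beta)$ for every mutual pair $\alpha<\beta$ of $f_e$.
\end{enumerate}
The filter is \emph{uniform} iff all its elements have size $\lambda$.
\end{definition}

Dowker showed that no cardinal below $\aleph_2$ carries such a filter.
Rudin publicized the problem in \cite{Ru84}, where she solved two related problems, and again in \cite{Ru88}.
To the best of our knowledge, all the positive results obtained so far in the presence of the axiom of choice are consistency results.
Balogh and Gruenhage, \cite{BG}, forced a Dowker filter over $\omega_2$.
Cummings and Morgan, \cite{CM}, showed that $Add(\kappa,\kappa^{++})$ adds one over $\kappa^+$ whenever $\kappa=\kappa^{<\kappa}>\aleph_0$.
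The work closest to ours is that of Garti and Hayut, \cite{GH}, who include uniformity in the definition.
Their two theorems assert that a Dowker filter over $\kappa^+$ can be forced together with $2^\kappa=\kappa^+$ for regular uncountable $\kappa$, and that one can be forced over the successor of a strong limit singular cardinal of uncountable cofinality, starting from a measurable cardinal of Mitchell order $\omega_1$.
They close their sections with the following problems, \cite[Questions 2.3 and 3.4]{GH}, the first of which goes back to Dowker.

\begin{question}
\label{qzfc} Does ZFC prove that some successor cardinal carries a Dowker filter?
\end{question}

\begin{question}
\label{qomega} Can there be a uniform Dowker filter over $\mu^+$, where $\mu$ is a strong limit cardinal of countable cofinality?
\end{question}

Both answers are positive.
Neither forcing nor any assumption on cardinal arithmetic is needed.

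\begin{theorem}
\label{thmmain} There is a Dowker filter over $\omega_2$.
Moreover, a cardinal $\lambda$ carries a uniform Dowker filter iff $\lambda\geq\aleph_2$.
\end{theorem}

The passage from $\omega_2$ to larger cardinals is elementary, and the anti-freeness of the resulting filters is already witnessed inside $\omega_2$.
It is natural to ask for examples which owe nothing to smaller cardinals.
Call a filter over $\kappa^+$ \emph{sharp} iff it contains the complement of every set of size less than $\kappa$.
Given a sharp filter and a set $X$ of size at most $\kappa$, one can remove all the mutual pairs inside $X$: well-order $X$ in type $|X|$, and delete from $f(\alpha)$ the predecessors of $\alpha$.
The same argument, applied to $X=\kappa^+$, shows that a Dowker filter over $\kappa^+$ cannot contain the complement of every set of size $\kappa$.

\begin{theorem}
\label{thmsharp} There is a sharp uniform Dowker filter over $\kappa^+$ in each of the following cases:
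\begin{enumerate}
\item [$(a)$] $\kappa$ is regular and uncountable.
\item [$(b)$] $\kappa$ is singular and $\kappa^+\nrightarrow[\kappa^+]^2_{\kappa^+}$.
\end{enumerate}
\end{theorem}

The partition relation in $(b)$ holds in ZFC for $\kappa=\aleph_\omega$ (see \cite{Sh94} and \cite{Ei}), and it holds whenever $2^\kappa=\kappa^+$, by \cite{EHR}.

Let us describe the idea.
If $e(\alpha)\neq e(\beta)$ then a code for $e$ must delete one of these two ordinals from the set attached to the other.
We specify a rule for this decision, and let the resulting codes generate the filter.
Each value $f(\beta)$ is then governed by finitely many generators, and each generator has an ordinal index.
Indices which are at least $\beta$ can be handled by a strong coloring.
Indices below $\beta$ are constant on stationary sets, and the coloring gives no control over them.
We therefore let the coloring act only on a certain set of pairs, which we call a \emph{gate}.
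A gate avoids the constant indices, yet it is large enough for the coloring to do its work.
Over $\omega_2$ we obtain a gate by comparing an Ulam matrix with the length of the walks of Todorcevic, \cite{To}.
The use of threads in Claim \ref{clmblocks} is adapted from \cite{CM} and \cite{GH}, but no result of these papers is used.

We fix some conventions.
Except in Theorem \ref{thmuniform}, $\kappa$ is an uncountable cardinal and $\lambda=\kappa^+$.
We identify $[\lambda]^2$ with $\{(\alpha,\beta):\alpha<\beta<\lambda\}$.
For sets of ordinals, $x<y$ means that every element of $x$ is below every element of $y$.
A sequence $(x_i:i\in\lambda)$ of non-empty finite subsets of $\lambda$ is \emph{separated} iff $x_i<x_j$ whenever $i<j$.
The range of such a sequence is a \emph{separated family}.
The principle ${\rm Pr}_1(\lambda,\lambda,\kappa,\aleph_0)$ says that there is $c:[\lambda]^2\rightarrow\kappa$ such that for every separated $(x_i:i\in\lambda)$ and every $\zeta\in\kappa$ there are $i<j$ for which $c$ is constantly $\zeta$ on $x_i\times x_j$.

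\begin{theorem}
\label{thmpr} ${\rm Pr}_1(\lambda,\lambda,\kappa,\aleph_0)$ holds in the following cases:
\begin{enumerate}
\item [$(a)$] $($Shelah$)$ $\kappa$ is regular and uncountable.
\item [$(b)$] $($Rinot, building on Eisworth$)$ $\kappa$ is singular and $\lambda\nrightarrow[\lambda]^2_\lambda$.
\end{enumerate}
\end{theorem}

The case $\kappa=\aleph_1$, which is the only one needed for Theorem \ref{thmmain}, is proved in \cite{Sh97}.
All the instances of $(a)$ follow from \cite{Ri14}, where the principle is derived, even with $\lambda$ colors, for every regular $\lambda>\aleph_1$ with a non-reflecting stationary subset.
Part $(b)$ follows from \cite[Theorem 1]{Ri12}.
We apply these results through the next lemma, an instance of Shelah's passage from ${\rm Pr}_1$ to ${\rm Pr}_0$ in \cite{Sh94}.

\begin{lemma}
\label{lempattern} Assume ${\rm Pr}_1(\lambda,\lambda,\kappa,\aleph_0)$. \newline
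There is $d:[\lambda]^2\rightarrow\kappa$ with the following property.
Suppose that $(x_i\cup y_i:i\in\lambda)$ is separated, $\alpha_i\in x_i$ and $h_i:y_i\rightarrow\kappa$ for every $i\in\lambda$.
Then there are $i<j$ such that for every $\gamma\in y_j$:
\begin{enumerate}
\item [$(a)$] $d(\alpha_i,\gamma)=h_j(\gamma)$.
\item [$(b)$] $d(\alpha,\gamma)=0$ for every $\alpha\in x_i-\{\alpha_i\}$.
\end{enumerate}
\end{lemma}

\pf
Let $c$ witness the assumption, and let $(r_\alpha:\alpha\in\lambda)$ be distinct elements of ${}^\kappa 2$.
Let $((w_\zeta,H_\zeta):\zeta\in\kappa)$ list all pairs $(w,H)$ with $w\in[\kappa]^{<\omega}$ and $H:{}^w2\times{}^w2\rightarrow\kappa$.
Put $d(\alpha,\gamma)=H_\zeta(r_\alpha\rest w_\zeta,r_\gamma\rest w_\zeta)$, where $\zeta=c(\alpha,\gamma)$.

For each $i$ choose a finite $w\subseteq\kappa$ such that the restrictions $r_\gamma\rest w$ for $\gamma\in x_i\cup y_i$ are distinct.
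Passing to a subsequence of length $\lambda$, we may assume that $w$, the restriction $r=r_{\alpha_i}\rest w$ and the function $H'=\{(r_\gamma\rest w,h_i(\gamma)):\gamma\in y_i\}$ do not depend on $i$.
Let $H(r,r')=H'(r')$ for $r'\in\dom H'$, and let $H$ be $0$ elsewhere.
Choose $\zeta$ with $(w_\zeta,H_\zeta)=(w,H)$.
Any $i<j$ for which $c$ is constantly $\zeta$ on $(x_i\cup y_i)\times(x_j\cup y_j)$ are as required.
\qedref{lempattern}

We also need the free set theorem of \cite{Ha}: if $F:\lambda\rightarrow[\lambda]^{<\kappa}$ then there is $J\in[\lambda]^\lambda$ such that $i\notin F(j)$ for all distinct $i,j\in J$.
Taking $F(j)=\{i:x_i\cap Z_j\neq\varnothing\}$ we obtain:

\begin{lemma}
\label{lemfree} If $(x_i:i\in\lambda)$ is separated and $Z_j\in[\lambda]^{<\kappa}$ for every $j\in\lambda$, then there is $J\in[\lambda]^\lambda$ such that $x_i\cap Z_j=\varnothing$ for all distinct $i,j\in J$.
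\end{lemma}
\qedref{lemfree}

In Section \ref{secgate} we show how a gate and a strong coloring produce a Dowker filter.
In Section \ref{secomega} we construct a gate over $\omega_2$ and prove Theorem \ref{thmmain}.
Section \ref{seclarge} completes the proof of Theorem \ref{thmsharp}.

\section{Dowker filters and strong colorings}
\label{secgate}

In this section we reduce the existence of a Dowker filter to a statement about sets of pairs, in which neither filters nor partitions appear.

\begin{definition}
\label{defgate} Gates. \newline
Let $R\subseteq[\lambda]^2$.
\begin{enumerate}
\item [$(\aleph)$] For $P,Q\subseteq\lambda$, we say that $R$ \emph{joins} $P$ to $Q$ iff the following holds. For every unbounded $A\subseteq\lambda$ with $A\subseteq P$ and every separated family $\mathcal{Y}$ of subsets of $Q$, there are $\alpha_i\in A$ and $y_i\in\mathcal{Y}$ such that $(\{\alpha_i\}\cup y_i:i\in\lambda)$ is separated and $\{\alpha_i\}\times y_j\subseteq R$ whenever $i<j$.
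\item [$(\beth)$] An \emph{assignment} is a sequence $(a_\beta:\beta\in\lambda)$ of finite subsets of $\lambda$ with $\beta\in a_\beta$. A \emph{block} for it is a stationary set $A\subseteq\lambda$ such that $a_\beta\cap\beta$ is the same set $t_A$ for all $\beta\in A$.
\item [$(\gimel)$] An ordered pair of blocks $(A,B)$ is \emph{linked} iff $R$ is disjoint from $t_A\times B$ and from $t_B\times A$, and $R$ joins $A$ to $\bigcup_{\beta\in B}a_\beta$.
\item [$(\daleth)$] $R$ is a \emph{gate} over $\lambda$ iff for every assignment and every $g:\lambda\rightarrow\omega$ there is $n\in\omega$ with the following property. For every $m\in\omega$ there are blocks $A_0,\ldots,A_{m-1}\subseteq g^{-1}\{n\}$ such that $(A_l,A_k)$ is linked whenever $k<l<m$.
\end{enumerate}
\end{definition}

By Fodor's lemma every stationary set contains a block.
A linked pair remains linked when its blocks are replaced by stationary subsets.

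\begin{theorem}
\label{thmgate} Suppose that ${\rm Pr}_1(\lambda,\lambda,\kappa,\aleph_0)$ holds and that there is a gate over $\lambda=\kappa^+$. \newline
Then there is a sharp uniform Dowker filter over $\lambda$.
\end{theorem}

\pf
Let $R$ be a gate and let $d$ be as in Lemma \ref{lempattern}.
A set $O\subseteq{}^\lambda 2$ is \emph{supported} by $w\subseteq\lambda$ iff the truth of $e\in O$ depends only on $e\rest w$.
For each $\beta\in\lambda$, at most $\kappa$ sets are supported by finite subsets of $\beta+1$.
List them, possibly with repetitions, as $(O^\beta_\zeta:\zeta\in\kappa)$, where $O^\beta_0=\varnothing$ and $O^\beta_1={}^\lambda 2$.
For $\alpha<\beta$ let
\[
O(\alpha,\beta)=\begin{cases}
O^\beta_{d(\alpha,\beta)} & \text{if } (\alpha,\beta)\in R,\\
\varnothing & \text{otherwise}.
\end{cases}
\]
For $e\in{}^\lambda 2$ and $\gamma\in\lambda$ define
\begin{align*}
I_e(\gamma)={}&\{\beta>\gamma:e(\beta)\neq e(\gamma)\wedge e\in O(\gamma,\beta)\}\\
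&\cup\{\alpha<\gamma:e(\alpha)\neq e(\gamma)\wedge e\notin O(\alpha,\gamma)\}.
\end{align*}
Let $\mathscr{F}$ consist of the sets $X\subseteq\lambda$ such that $\lambda-X$ is covered by finitely many sets of the form $I_e(\gamma)$ together with a set of size less than $\kappa$.
Then $\mathscr{F}$ is closed under supersets and finite intersections, and it contains the complement of every set of size less than $\kappa$.

The function $f_e(\gamma)=\lambda-I_e(\gamma)$ codes $e$.
Indeed, if $\alpha<\beta$ and $e(\alpha)\neq e(\beta)$ then $\beta\in I_e(\alpha)$ or $\alpha\in I_e(\beta)$, according to whether $e\in O(\alpha,\beta)$ or not.

It remains to show that every $f:\lambda\rightarrow\mathscr{F}$ has a mutual pair above any given $\varepsilon\in\lambda$.
Applied to constant functions this shows that every element of $\mathscr{F}$ is unbounded, so it will also follow that $\mathscr{F}$ is proper and uniform.

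Fix $f$ and $\varepsilon$.
For each $\beta\in\lambda$ choose a finite set $a_\beta\ni\beta$, a positive integer $g(\beta)$, functions $e^\beta_u\in{}^\lambda 2$ for $u<g(\beta)$ and a set $Z_\beta\in[\lambda]^{<\kappa}$ such that
\begin{equation}
\label{eqcover}
\lambda-f(\beta)\subseteq Z_\beta\cup\bigcup\{I_{e^\beta_u}(\gamma):u<g(\beta),\ \gamma\in a_\beta\}.
\end{equation}
Let $n$ be given by Definition \ref{defgate}$(\daleth)$ for this assignment and this $g$.

\begin{claim}
\label{clmblocks} There are a linked pair of blocks $(A,B)$ inside $g^{-1}\{n\}$ and a set $O^*\subseteq{}^\lambda 2$, supported by a finite set $E$, such that for every $u<n$:
\begin{enumerate}
\item [$(a)$] If $\alpha\in A$ then $e^\alpha_u\notin O^*$.
\item [$(b)$] If $\beta\in B$ then either $e^\beta_u\in O^*$, or $e^\beta_u$ is constant on $(A\cup B)\cap\beta$.
\end{enumerate}
\end{claim}

\pf
Take blocks $A_k\subseteq g^{-1}\{n\}$ for $k\leq 2^n$ such that $(A_l,A_k)$ is linked whenever $k<l$.
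Call $e\in{}^\lambda 2$ a \emph{$u$-thread} of a set $X\subseteq g^{-1}\{n\}$ iff $e^\beta_u\rest\beta=e\rest\beta$ for every $\beta\in X$.
An unbounded set has at most one $u$-thread.
Shrinking the blocks finitely many times, we arrange that for all $k$ and $u$, either $A_k$ has a $u$-thread or no stationary subset of $A_k$ has one.

Let $\mathscr{U}_k$ be an ultrafilter over $\lambda$ which contains $A_k$ and all the clubs.
All its elements are stationary.
Let $e_{k,u}\in{}^\lambda 2$ be the pointwise $\mathscr{U}_k$-limit of $(e^\beta_u:\beta\in A_k)$, and put $T_k=\{e_{k,u}:u<n\}$.
If $A_k$ has a $u$-thread, then this thread is $e_{k,u}$.
Define $p_k:T_k\rightarrow 2$ by letting $p_k(e)$ be the value which $e$ takes on a set in $\mathscr{U}_k$.
Let $T=\bigcup_kT_k$.
Each $p_k$ has at least $2^{|T|-n}$ extensions in ${}^T2$, and there are $2^n+1$ indices $k$.
Hence we can fix $k<l$ such that $p_k$ and $p_l$ agree on $T_k\cap T_l$.

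Let $B'=\{\beta\in A_k:\forall e\in T_k,\ e(\beta)=p_k(e)\}$, so $B'\in\mathscr{U}_k$.
Suppose that $u<n$ and that $e\in T_l$ is not a $u$-thread of $A_k$.
Then $\{\beta\in A_k:e^\beta_u\rest\beta=e\rest\beta\}$ is non-stationary.
Otherwise $A_k$ would have a $u$-thread by our arrangement, and by uniqueness this thread would be $e$.
Apply Fodor's lemma to the first point of difference between $e^\beta_u$ and $e$, successively for each of the finitely many such pairs $(u,e)$.
We obtain a stationary $B\subseteq B'$ and a finite $E\subseteq\lambda$ such that for all $\beta\in B$, $u<n$ and $e\in T_l$,
\begin{equation}
\label{eqthread}
e^\beta_u\rest E=e\rest E\quad\Longrightarrow\quad e\text{ is a $u$-thread of }A_k.
\end{equation}
Let $A$ be the set of $\alpha\in A_l$ such that $e^\alpha_u\rest E=e_{l,u}\rest E$ for all $u<n$ and $e(\alpha)=p_l(e)$ for all $e\in T_l$.
Then $A\in\mathscr{U}_l$, so $(A,B)$ is a linked pair of blocks.
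Let $O^*$ be the set of functions whose restriction to $E$ differs from $e\rest E$ for every $e\in T_l$.

Part $(a)$ holds by the definition of $A$.
For $(b)$, assume that $\beta\in B$ and $e^\beta_u\notin O^*$.
By \eqref{eqthread} some $e\in T_l$ is a $u$-thread of $A_k$.
Thus $e=e_{k,u}\in T_k\cap T_l$ and $e^\beta_u\rest\beta=e\rest\beta$.
Since $e$ takes the value $p_l(e)$ on $A$ and the same value $p_k(e)$ on $B$, part $(b)$ follows.
\qedref{clmblocks}

Removing initial segments, we assume that $A$ and $B$ lie above $\{\varepsilon\}\cup E\cup t_A\cup t_B$.
Write $a^+_\beta=a_\beta-\beta$ for the set of elements of $a_\beta$ which are at least $\beta$.
Choose a separated family $\mathcal{Y}$, each of whose members has the form
\[
y=a^+_{\beta_0}\cup\cdots\cup a^+_{\beta_n},\qquad\text{where }\beta_0,\ldots,\beta_n\in B\text{ and }a^+_{\beta_0}<\cdots<a^+_{\beta_n}.
\]
For such a set $y$ and for $s\leq n$, let
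\[
O_{y,s}=O^*\cup\{e\in{}^\lambda 2:\forall q<s,\ e(\beta_q)\neq e(\beta_s)\}.
\]
This set is supported by $E\cup\{\beta_0,\ldots,\beta_s\}\subseteq\beta_s+1$.
So we can define $h_y:y\rightarrow\kappa$ in such a way that $O^{\beta_s}_{h_y(\beta_s)}=O_{y,s}$ for every $s\leq n$, and $h_y(\gamma)=1$ for every other $\gamma\in y$.

Since $(A,B)$ is linked, there are $\alpha_i\in A$ and $y_i\in\mathcal{Y}$ for $i\in\lambda$ as in Definition \ref{defgate}$(\aleph)$.
Put $x_i=a^+_{\alpha_i}$.
Passing to a subsequence, we may assume that $(x_i\cup y_i:i\in\lambda)$ is separated.
By Lemma \ref{lemfree} we may also assume that $x_i\cup y_i$ is disjoint from $Z_\gamma$ whenever $\gamma\in x_j\cup y_j$ and $j\neq i$.
Now apply Lemma \ref{lempattern} with $h_i=h_{y_i}$ to obtain $i<j$.
Write $\alpha=\alpha_i$ and $y=y_j$, and let $\beta_0,\ldots,\beta_n$ be the ordinals attached to $y$.
As $\{\alpha\}\times y\subseteq R$, the following hold for every $s\leq n$:
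\begin{enumerate}
\item [$(i)$] $O(\alpha,\beta_s)=O_{y,s}$.
\item [$(ii)$] $O(\alpha,\gamma)={}^\lambda 2$ for every $\gamma\in a^+_{\beta_s}-\{\beta_s\}$.
\item [$(iii)$] $O(\gamma,\beta_s)=\varnothing$ for every $\gamma\in a^+_\alpha-\{\alpha\}$.
\item [$(iv)$] $O(\gamma,\beta_s)=\varnothing$ for every $\gamma\in t_A$, and $O(\gamma,\alpha)=\varnothing$ for every $\gamma\in t_B$.
\item [$(v)$] $\alpha\notin Z_{\beta_s}$ and $\beta_s\notin Z_\alpha$.
\end{enumerate}
Here $(iv)$ holds because $R$ is disjoint from $t_A\times B$ and $t_B\times A$.

We show first that $\alpha\in f(\beta_s)$ for every $s\leq n$.
By \eqref{eqcover} and $(v)$ it is enough to check that $\alpha\notin I_e(\gamma)$, where $e=e^{\beta_s}_u$ for some $u<n$ and $\gamma\in a_{\beta_s}$.
If $\gamma<\beta_s$ then $\gamma\in t_B$, so $\gamma<\alpha$ and $(iv)$ applies.
If $\gamma>\beta_s$ then $(ii)$ applies.
Finally let $\gamma=\beta_s$.
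We may assume that $e(\alpha)\neq e(\beta_s)$.
By Claim \ref{clmblocks}$(b)$, either $e\in O^*$, or $e(\beta_q)=e(\alpha)\neq e(\beta_s)$ for every $q<s$.
In both cases $e\in O_{y,s}=O(\alpha,\beta_s)$, and hence $\alpha\notin I_e(\beta_s)$.

We show next that $\beta_s\in f(\alpha)$ for some $s\leq n$.
Let $e=e^\alpha_u$ where $u<n$.
By $(iii)$ and $(iv)$, no $\beta_s$ belongs to $I_e(\gamma)$ for $\gamma\in a_\alpha-\{\alpha\}$.
Suppose that $\beta_s\in I_e(\alpha)$.
Then $e(\beta_s)\neq e(\alpha)$ and $e\in O_{y,s}$.
By Claim \ref{clmblocks}$(a)$ we have $e\notin O^*$, so $e(\beta_q)\neq e(\beta_s)$ for every $q<s$.
In other words, $s$ is the least index for which $e(\beta_s)\neq e(\alpha)$.
Thus each of the $n$ functions $e^\alpha_u$ rules out at most one of the $n+1$ ordinals $\beta_0,\ldots,\beta_n$.
By \eqref{eqcover} and $(v)$, any remaining $\beta_s$ belongs to $f(\alpha)$.
Then $\alpha<\beta_s$ is a mutual pair of $f$ above $\varepsilon$.
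\qedref{thmgate}

\begin{remark}
\label{remlocal}
The set $f_e(\alpha)$ defined above depends on values of $e$ beyond $\alpha$, and this cannot be avoided.
Suppose that every $e$ has a code $f_e$ such that $f_e(\alpha)$ depends only on $e\rest(\alpha+1)$.
Let $\bar 0$ be the zero function, let $\chi_\beta$ be the characteristic function of $\{\beta\}$, and put $f(\beta)=f_{\bar 0}(\beta)\cap f_{\chi_\beta}(\beta)$.
If $\alpha<\beta$ then $f_{\bar 0}(\alpha)=f_{\chi_\beta}(\alpha)$.
So a mutual pair $\alpha<\beta$ of $f$ would be a mutual pair of $f_{\chi_\beta}$, which is impossible.
The codes in the arXiv version of \cite{GH} are computed from names for $e\rest(\alpha+1)$, so this observation appears to expose a gap in the proofs given there.
In any case, the existence statements of that paper follow from Theorem \ref{thmmain}.
\end{remark}

\section{The second uncountable cardinal}
\label{secomega}

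We shall construct a gate from a function which is unbounded on large rectangles, but whose growth is under control on short sequences.
The construction is stated with a parameter $\theta$, since it will be used again at successors of singular cardinals.

\begin{lemma}
\label{lemulam} The gate lemma. \newline
Assume that $\theta$ is an infinite regular cardinal, $\theta^+<\lambda$, and $\sigma:[\lambda]^2\rightarrow\theta$ satisfies:
\begin{enumerate}
\item [$(a)$] For every $\tau\in\theta$, the set $\{(\alpha,\beta)\in[\lambda]^2:\sigma(\alpha,\beta)\geq\tau\}$ joins $\lambda$ to $\lambda$.
\item [$(b)$] For every sequence $(t_\xi:\xi\in\theta^+)$ of finite subsets of $\lambda$ there are an unbounded $I\subseteq\theta^+$ and ordinals $\tau_\xi\in\theta$ for $\xi\in I$ with the following property. For every sufficiently large $\beta\in\lambda$ there are $\tau\in\theta$ and $\nu\in\theta^+$ such that $\sigma(\gamma,\beta)\leq\tau_\xi+\tau$ whenever $\nu\leq\xi\in I$ and $\gamma\in t_\xi$.
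\end{enumerate}
Then there is a gate over $\lambda$.
\end{lemma}

\pf
Fix $\pi:\lambda\rightarrow\theta^+$ all of whose fibers are stationary, and an injection $\varphi_\xi:\xi\rightarrow\theta$ for each $\xi\in\theta^+$.
Let
\[
R=\{(\alpha,\beta)\in[\lambda]^2:\pi(\beta)<\pi(\alpha)\ \wedge\ \varphi_{\pi(\alpha)}(\pi(\beta))\leq\sigma(\alpha,\beta)\}.
\]
Suppose that an assignment $(a_\beta:\beta\in\lambda)$ and $g:\lambda\rightarrow\omega$ are given.
For each $\xi\in\theta^+$ choose a block $A_\xi\subseteq\pi^{-1}\{\xi\}$ on which $g(\beta)$ has a constant value $n_\xi$ and $\pi[a_\beta]$ has a constant value $P_\xi$.
This is possible since $\theta^+<\lambda$.
Write $t_\xi=t_{A_\xi}$, and let $I$ and $(\tau_\xi:\xi\in I)$ be given by $(b)$.

For each $\eta\in I$, shrink $A_\eta$ to a stationary set which lies above all the sets $t_\xi$, and on which $(b)$ holds with fixed witnesses $\tau'_\eta\in\theta$ and $\nu_\eta\in\theta^+$.
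Then shrink $I$, keeping it unbounded in $\theta^+$, so that:
\begin{enumerate}
\item [$(i)$] $n_\eta=n$ and $\tau'_\eta=\tau'$ do not depend on $\eta\in I$.
\item [$(ii)$] If $\eta<\xi$ are in $I$ then $\nu_\eta\leq\xi$ and $P_\eta\subseteq\xi$.
\end{enumerate}
For $\xi\in I$ let
\[
K_\xi=\bigcup_{\gamma\in t_\xi}\{\eta<\pi(\gamma):\varphi_{\pi(\gamma)}(\eta)\leq\tau_\xi+\tau'\}.
\]
Since $t_\xi$ is finite and each $\varphi_{\pi(\gamma)}$ is injective, $|K_\xi|<\theta$.

We claim that $(A_\xi,A_\eta)$ is linked whenever $\eta<\xi$ are in $I$ and $\eta\notin K_\xi$.
If $\gamma\in t_\eta$ and $\alpha\in A_\xi$ then $\pi(\gamma)\in P_\eta\subseteq\xi=\pi(\alpha)$, so $(\gamma,\alpha)\notin R$.
If $\gamma\in t_\xi$, $\beta\in A_\eta$ and $(\gamma,\beta)\in R$, then $\eta<\pi(\gamma)$ and
\[
\varphi_{\pi(\gamma)}(\eta)\leq\sigma(\gamma,\beta)\leq\tau_\xi+\tau',
\]
contrary to $\eta\notin K_\xi$.
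Finally, let $Q=\bigcup_{\beta\in A_\eta}a_\beta$, so that $\pi[Q]=P_\eta\subseteq\xi$.
Every pair $\alpha<\gamma$ with $\alpha\in A_\xi$, $\gamma\in Q$ and $\sigma(\alpha,\gamma)\geq\max\varphi_\xi[P_\eta]$ belongs to $R$.
Hence $R$ joins $A_\xi$ to $Q$, by $(a)$.

Given $m\in\omega$, choose subsets $I_0<\cdots<I_{m-1}$ of $I$, each of size $\theta$.
By downward induction on $k<m$ pick $\xi_k\in I_k-\bigcup_{k<l<m}K_{\xi_l}$.
The blocks $A_{\xi_0},\ldots,A_{\xi_{m-1}}$ are as required in Definition \ref{defgate}$(\daleth)$.
\qedref{lemulam}

For every limit ordinal $0<\beta<\omega_2$ fix a club $C_\beta\subseteq\beta$ of order type $\cf(\beta)$, and let $C_{\beta+1}=\{\beta\}$ for every $\beta\in\omega_2$.
For $\alpha\leq\beta$, the \emph{walk} from $\beta$ to $\alpha$ is the sequence $\beta=\beta_0>\cdots>\beta_k=\alpha$ in which $\beta_{i+1}=\min(C_{\beta_i}-\alpha)$.
Its number of steps $k$ is denoted by $\rho_2(\alpha,\beta)$.

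\begin{lemma}
\label{lemwalk} The walking lemma. \newline
The function $\sigma=\rho_2$ satisfies the assumptions of Lemma \ref{lemulam}, with $\theta=\omega$ and $\lambda=\omega_2$.
\end{lemma}

\pf
We use a standard property of walks.
If $\delta<\beta<\omega_2$ and $\cf(\delta)=\omega_1$, then
\begin{equation}
\label{eqwalk}
\rho_2(\alpha,\beta)=\rho_2(\alpha,\delta)+\rho_2(\delta,\beta)\quad\text{for all sufficiently large }\alpha<\delta.
\end{equation}
Indeed, let $\beta_0>\cdots>\beta_k$ be the walk from $\beta$ to $\delta$.
For $i<k$ the set $C_{\beta_i}\cap\delta$ is a proper initial segment of $C_{\beta_i}$, so it is countable and hence bounded in $\delta$.
If $\alpha<\delta$ lies above these finitely many sets, then the walk from $\beta$ to $\alpha$ begins with $\beta_0,\ldots,\beta_k$.

To prove $(a)$, fix an unbounded $A\subseteq\omega_2$ and a separated family $\mathcal{Y}$.
We verify the following by induction on $k\in\omega$.
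\begin{enumerate}
\item [$(*)_k$] There is $\varepsilon\in\omega_2$ such that for every $\eta\in\omega_2$, some $y\in\mathcal{Y}$ lies above $\eta$ and satisfies $\rho_2(\alpha,\gamma)\geq k$ whenever $\varepsilon<\alpha\leq\eta$ and $\gamma\in y$.
\end{enumerate}
For $k=0$ this is clear.
Suppose that $\varepsilon$ witnesses $(*)_k$.
For each $\delta\in(\varepsilon,\omega_2)$ of cofinality $\omega_1$ choose $y_\delta\in\mathcal{Y}$ above $\delta$ with $\rho_2(\delta,\gamma)\geq k$ for all $\gamma\in y_\delta$.
By \eqref{eqwalk} there is $\varepsilon_\delta<\delta$ such that $\rho_2(\alpha,\gamma)\geq k+1$ whenever $\varepsilon_\delta<\alpha<\delta$ and $\gamma\in y_\delta$.
By Fodor's lemma some ordinal is equal to $\varepsilon_\delta$ for unboundedly many $\delta$, and this ordinal witnesses $(*)_{k+1}$.

Given $k$, and $\varepsilon$ as in $(*)_k$, we choose $\alpha_j$ and $y_j$ by induction on $j\in\omega_2$.
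Let $\eta\in\omega_2$ bound all the ordinals chosen so far.
Take $y_j$ as provided by $(*)_k$ for $\eta$, and take $\alpha_j\in A$ above $\varepsilon$ and $\eta$.
Then $(\{\alpha_j\}\cup y_j:j\in\omega_2)$ is separated, and $\rho_2\geq k$ on $\{\alpha_i\}\times y_j$ whenever $i<j$.

To prove $(b)$, let $(t_\xi:\xi\in\omega_1)$ be given.
Every $\omega_1$-sequence of ordinals has an uncountable subsequence which is constant or strictly increasing.
So there are an uncountable $I\subseteq\omega_1$ and $m\in\omega$ such that $t_\xi=\{\gamma_{\xi,u}:u<m\}$ for $\xi\in I$, and each sequence $(\gamma_{\xi,u}:\xi\in I)$ is constant or strictly increasing.
Let $\delta_u=\sup_{\xi\in I}\gamma_{\xi,u}$ and $\tau_\xi=\sum_{u<m}\rho_2(\gamma_{\xi,u},\delta_u)$.
Suppose that $\beta$ is above every $\delta_u$, and let $\tau=\sum_{u<m}\rho_2(\delta_u,\beta)$.
For each $u<m$ and all sufficiently large $\xi\in I$ we have
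\[
\rho_2(\gamma_{\xi,u},\beta)=\rho_2(\gamma_{\xi,u},\delta_u)+\rho_2(\delta_u,\beta)\leq\tau_\xi+\tau.
\]
This is trivial if the $u$th sequence is constant.
If it is increasing then $\cf(\delta_u)=\omega_1$, and \eqref{eqwalk} applies.
\qedref{lemwalk}

We can now answer Question \ref{qzfc}.

\begin{theorem}
\label{thmomega} There is a sharp uniform Dowker filter over $\omega_2$.
\end{theorem}

\pf
By Lemmata \ref{lemulam} and \ref{lemwalk} there is a gate over $\omega_2$.
Apply Theorem \ref{thmgate} and Theorem \ref{thmpr}$(a)$ with $\kappa=\aleph_1$.
\qedref{thmomega}

Together with Dowker's lower bound, the next statement completes the proof of Theorem \ref{thmmain}.
The case $\lambda=\beth_\omega^+$ answers Question \ref{qomega}.

\begin{theorem}
\label{thmuniform} Every cardinal $\lambda>\aleph_2$ carries a uniform Dowker filter.
\end{theorem}

\pf
Let $\mathscr{F}$ be the filter of Theorem \ref{thmomega}; it contains every cofinite subset of $\omega_2$.
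Put $L=\lambda-\omega_2$, and fix $w:L\rightarrow[\omega_2]^{<\omega}$ which takes each value $\lambda$ many times.
For a finite $s\subseteq\omega_2$ let $L_s=\{\beta\in L:s\subseteq w(\beta)\}$.
Then $|L_s|=\lambda$ and $L_s\cap L_{s'}=L_{s\cup s'}$.
Hence
\[
\mathscr{D}=\{X\subseteq\lambda:X\cap\omega_2\in\mathscr{F}\ \wedge\ \exists s\in[\omega_2]^{<\omega},\ |L_s-X|<\lambda\}
\]
is a uniform filter over $\lambda$.
It is anti-free, since for $f:\lambda\rightarrow\mathscr{D}$ the function $\alpha\mapsto f(\alpha)\cap\omega_2$ on $\omega_2$ has a mutual pair.

Given $e\in{}^\lambda 2$, let $f':\omega_2\rightarrow\mathscr{F}$ code $e\rest\omega_2$.
Define $f:\lambda\rightarrow\mathscr{D}$ by
\[
f(\alpha)=f'(\alpha)\cup L_{\{\alpha\}}\ \text{ for }\alpha\in\omega_2,\qquad
f(\beta)=(\omega_2-w(\beta))\cup(\lambda-\beta)\ \text{ for }\beta\in L.
\]
If $\alpha\in\omega_2$ and $\beta\in L$, then $\beta\in f(\alpha)$ iff $\alpha\in w(\beta)$ iff $\alpha\notin f(\beta)$.
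If $\beta<\beta'$ are in $L$, then $\beta\notin f(\beta')$.
So every mutual pair of $f$ is a mutual pair of $f'$, and $f$ codes $e$.
\qedref{thmuniform}

\section{Successors of larger cardinals}
\label{seclarge}

In view of Theorems \ref{thmpr}, \ref{thmgate} and \ref{thmomega}, Theorem \ref{thmsharp} will follow once we find a gate over $\kappa^+$ for every $\kappa>\aleph_1$.
We do this in ZFC, beginning with regular cardinals.
Here walks are not needed, because a set of size $\aleph_1$ can be covered by a single small set.

\begin{theorem}
\label{thmregular} If $\kappa>\aleph_1$ is regular, then there is a gate over $\lambda=\kappa^+$.
\end{theorem}

\pf
For each $\delta\in\lambda$ fix a surjection $\psi_\delta:\kappa\rightarrow\delta+1$, and let $\mathcal{N}=\{\psi_\delta[\nu]:\delta\in\lambda,\nu\in\kappa\}$.
Then $\mathcal{N}\subseteq[\lambda]^{<\kappa}$, $|\mathcal{N}|\leq\lambda$, and every subset of $\lambda$ of size at most $\aleph_1$ is contained in a member of $\mathcal{N}$.
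Call $\mathcal{M}\subseteq\mathcal{N}$ \emph{big} iff every finite subset of $\lambda$ is contained in a member of $\mathcal{M}$.
If $\mathcal{N}$ is split into at most $\aleph_1$ pieces then one of them is big.
Otherwise we could choose a finite counterexample for each piece, and no member of $\mathcal{N}$ would contain their union.

Attach to each $\beta\in\lambda$ a pair $(\pi(\beta),N_\beta)\in\omega_1\times\mathcal{N}$, in such a way that each pair is used on a stationary set.
Let
\[
R=\{(\alpha,\beta)\in[\lambda]^2:\pi(\beta)<\pi(\alpha)\ \wedge\ \alpha\notin N_\beta\}.
\]
Suppose that an assignment and $g:\lambda\rightarrow\omega$ are given.
For each $(\xi,N)\in\omega_1\times\mathcal{N}$ choose a block $A(\xi,N)$ of ordinals to which this pair is attached, on which $g(\beta)$ and $\max\pi[a_\beta]$ have constant values $n(\xi,N)$ and $\nu(\xi,N)$.
Write $t(\xi,N)=t_{A(\xi,N)}$.

We claim that if $\xi'>\nu(\xi,N)$ and $t(\xi',N')\subseteq N$, then the blocks $A=A(\xi',N')$ and $B=A(\xi,N)$ form a linked pair $(A,B)$.
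The set $R$ misses $t_A\times B$, since $t_A\subseteq N_\beta$ for every $\beta\in B$.
It misses $t_B\times A$, since $\pi$ is below $\xi'$ on $t_B$ and equals $\xi'$ on $A$.
Now let $A'\subseteq A$ be unbounded, and let $\mathcal{Y}$ be a separated family of subsets of $\bigcup_{\beta\in B}a_\beta$.
Choose $\alpha_i\in A'$ and $y_i\in\mathcal{Y}$ so that $(\{\alpha_i\}\cup y_i:i\in\lambda)$ is separated.
By Lemma \ref{lemfree} we may assume that $\alpha_i\notin N_\gamma$ whenever $\gamma\in y_j$ and $i\neq j$.
Since $\pi(\gamma)<\xi'=\pi(\alpha_i)$ for such $\gamma$, we get $\{\alpha_i\}\times y_j\subseteq R$ for $i<j$.
This proves the claim.

For each $\xi\in\omega_1$ there are $n_\xi\in\omega$ and $\nu_\xi\in\omega_1$ such that
\[
\mathcal{M}_\xi=\{N\in\mathcal{N}:n(\xi,N)=n_\xi\wedge\nu(\xi,N)=\nu_\xi\}
\]
is big.
Choose $n\in\omega$ and an increasing sequence $(\xi_k:k\in\omega)$ with $n_{\xi_k}=n$ and $\xi_{k+1}>\nu_{\xi_k}$ for every $k$.
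Given $m\in\omega$, by downward induction on $k<m$ pick $N^k\in\mathcal{M}_{\xi_k}$ which contains $t(\xi_l,N^l)$ whenever $k<l<m$.
By the claim, the blocks $A(\xi_k,N^k)$ for $k<m$ are as required.
\qedref{thmregular}

At a singular cardinal we return to the gate lemma, with a scale in place of walks.

\begin{theorem}
\label{thmsingular} If $\kappa$ is singular, then there is a gate over $\lambda=\kappa^+$.
\end{theorem}

\pf
Let $\theta=\cf(\kappa)$, so $\theta^+<\lambda$.
By Shelah's theorem on scales, \cite{Sh94}, there are an increasing sequence $(\kappa_\iota:\iota\in\theta)$ of regular cardinals with limit $\kappa$, and a sequence $(s_\alpha:\alpha\in\lambda)$ which is increasing and cofinal in $\prod_{\iota\in\theta}\kappa_\iota$ under eventual domination.
For $\alpha<\beta$ let $\sigma(\alpha,\beta)$ be the least $\tau\in\theta$ such that $s_\alpha(\iota)<s_\beta(\iota)$ for all $\iota\geq\tau$.
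We check the assumptions of Lemma \ref{lemulam}.

For $(a)$, fix $\tau\in\theta$, an unbounded $A\subseteq\lambda$ and a separated family $\mathcal{Y}$.
There is $\iota\geq\tau$ such that for every $\nu\in\kappa_\iota$ the set $\{\alpha\in A:s_\alpha(\iota)\geq\nu\}$ is unbounded.
Otherwise a single element of the product would dominate $s_\alpha$ on $[\tau,\theta)$ for all sufficiently large $\alpha\in A$, contrary to cofinality.
Since $\kappa_\iota<\lambda$, there is $\nu\in\kappa_\iota$ such that $\max_{\gamma\in y}s_\gamma(\iota)=\nu$ for $\lambda$ many $y\in\mathcal{Y}$.
Choose sets $y_i$ among these, and $\alpha_i\in A$ with $s_{\alpha_i}(\iota)\geq\nu$, so that $(\{\alpha_i\}\cup y_i:i\in\lambda)$ is separated.
Then $\sigma(\alpha_i,\gamma)>\iota\geq\tau$ whenever $i<j$ and $\gamma\in y_j$.

For $(b)$, choose $\delta\in\lambda$ above all the sets $t_\xi$.
If $\gamma<\delta<\beta$ then $\sigma(\gamma,\beta)\leq\max\{\sigma(\gamma,\delta),\sigma(\delta,\beta)\}$.
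So we may take $I=\theta^+$ and $\tau_\xi=\sup_{\gamma\in t_\xi}\sigma(\gamma,\delta)$, and for $\beta>\delta$ we may take $\tau=\sigma(\delta,\beta)$ and $\nu=0$.
\qedref{thmsingular}

Thus every successor cardinal above $\aleph_1$ carries a gate, and the hypothesis of Theorem \ref{thmsharp}$(b)$ serves only to provide the coloring.
Uniform Dowker filters exist without it, by Theorem \ref{thmmain}, but for sharp filters we have not been able to remove it.

\begin{question}
\label{qsharp} Does ZFC prove that there is a sharp Dowker filter over $\kappa^+$ for every singular cardinal $\kappa$?
\end{question}

\begin{thebibliography}{99}

\bibitem{BG}
Z.~Balogh and G.~Gruenhage, \emph{On a problem of C. H. Dowker}, J. Symbolic Logic \textbf{56} (1991), no.~4, 1284--1289.

\bibitem{CM}
J.~Cummings and C.~Morgan, \emph{Dowker and super-Dowker filters}, Proc. Amer. Math. Soc. \textbf{145} (2017), no.~12, 5381--5390.

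\bibitem{Do}
C.~H. Dowker, \emph{A problem in set theory}, J. London Math. Soc. \textbf{27} (1952), 371--374.

\bibitem{Ei}
T.~Eisworth, \emph{Successors of singular cardinals}, Handbook of set theory, Springer, Dordrecht, 2010, pp.~1229--1350.

\bibitem{EHR}
P.~Erd\H{o}s, A.~Hajnal and R.~Rado, \emph{Partition relations for cardinal numbers}, Acta Math. Acad. Sci. Hungar. \textbf{16} (1965), 93--196.

\bibitem{GH}
S.~Garti and Y.~Hayut, \emph{Dowker filters and Magidor forcing}, arXiv:1909.11891 (2019).

\bibitem{Ha}
A.~Hajnal, \emph{Proof of a conjecture of S. Ruziewicz}, Fund. Math. \textbf{50} (1961), 123--128.

\bibitem{Ri12}
A.~Rinot, \emph{Transforming rectangles into squares, with applications to strong colorings}, Adv. Math. \textbf{231} (2012), no.~2, 1085--1099.

\bibitem{Ri14}
A.~Rinot, \emph{Chain conditions of products, and weakly compact cardinals}, Bull. Symb. Log. \textbf{20} (2014), no.~3, 293--314.

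\bibitem{Ru84}
M.~E. Rudin, \emph{Two problems of Dowker}, Proc. Amer. Math. Soc. \textbf{91} (1984), no.~1, 155--158.

\bibitem{Ru88}
M.~E. Rudin, \emph{A few topological problems}, Comment. Math. Univ. Carolin. \textbf{29} (1988), no.~4, 743--746.

\bibitem{Sh94}
S.~Shelah, \emph{Cardinal arithmetic}, Oxford Logic Guides, vol.~29, Oxford University Press, 1994.

\bibitem{Sh97}
S.~Shelah, \emph{Colouring and non-productivity of $\aleph_2$-c.c.}, Ann. Pure Appl. Logic \textbf{84} (1997), no.~2, 153--174.

\bibitem{To}
S.~Todorcevic, \emph{Partitioning pairs of countable ordinals}, Acta Math. \textbf{159} (1987), 261--294.

\end{thebibliography}

\end{document}
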